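\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\dirichlet}{\mathsf d}
\newcommand{\fix}{\operatorname{\mathsf F}}
\newcommand{\orbit}{\operatorname{\mathsf O}}
\newcommand{\bigo}{\operatorname{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bs}{\mathbf s}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\cR}{\mathcal R}
\def\epsilon{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

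\title[Square-root error terms]{Square-root error terms for finite
combinatorial rank dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Everest, Miles, Stevens and Ward found the order of growth of the number of
closed orbits of a connected group endomorphism of finite combinatorial rank.
Suppose that the orbit Dirichlet series has a pole of order~$K$ at its abscissa
of convergence~$\sigma$. We show that the number of orbits of length at
most~$N$, divided by~$N^\sigma$, is an explicit polynomial in~$\log N$ up to an
error~$\bigo((\log N)^{(K-1)/2+\epsilon})$. The best possible exponent in the
error is identified with a Diophantine exponent, and the error is shown to be
unbounded when~$K\ge2$. We also give asymptotic formulas for a simple pole and
for disconnected groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a map~$\alpha\colon X\to X$, let~$\fix_\alpha(n)$ be the number of fixed
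points of~$\alpha^n$ and let~$\orbit_\alpha(n)$ be the number of closed orbits
of length~$n$. Put
\[
\pi_\alpha(N)=\sum_{n\le N}\orbit_\alpha(n),\qquad
\dirichlet_\alpha(z)=\sum_{n\ge1}\frac{\orbit_\alpha(n)}{n^z}.
\]
For hyperbolic toral automorphisms~$\pi_\alpha$ grows exponentially. Everest,
Miles, Stevens and Ward~\cite{EMSW} studied the opposite extreme among
endomorphisms of compact abelian groups, the systems of \emph{finite
combinatorial rank}. If such a system is connected, then~$\dirichlet_\alpha$ has
a finite abscissa of convergence~$\sigma$, and a pole there of some order~$K$.
Their main theorem~\cite[Th.~3.6]{EMSW} is that
\[
\begin{array}{ll}
\pi_\alpha(N)=C(\log N)^K+\bigo\bigl((\log N)^{K-1}\bigr)&\text{if }\sigma=0,\\[2pt]
\pi_\alpha(N)\asymp N^\sigma&\text{if }\sigma>0,\ K=1,\\[2pt]
\pi_\alpha(N)\sim CN^\sigma(\log N)^{K-1}&\text{if }\sigma>0,\ K\ge2.
\end{array}
\]
They suggest that Baker's theorem might supply an error term in the last case.

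Our main result, Theorem~\ref{thm:main}, halves the exponent~$K-1$:
\begin{equation}\label{eq:intro}
\pi_\alpha(N)=N^\sigma B_\alpha(\log N)
+\bigo\bigl(N^\sigma(\log N)^{(K-1)/2+\epsilon}\bigr).
\end{equation}
Here~$B_\alpha$ is an explicit polynomial, of degree~$K$ if~$\sigma=0$ and of
degree~$K-1$ otherwise. Theorem~\ref{thm:order} bounds the error from both
sides in terms of one Diophantine quantity, and so determines the best exponent
for each system. Theorem~\ref{thm:rest} gives asymptotic formulas in the two
cases where~\cite{EMSW} has none in general: a simple pole at~$\sigma>0$, and
disconnected groups.

Behind~\eqref{eq:intro} lies the problem of counting the
points~$\mathbf e\in\mathbb N_0^P$ with~$\sum e_p\log p\le t$, where~$P$ is a
set of~$K$ primes. Lattice points in such simplices were studied by Hardy and
Littlewood~\cite{HL}, Spencer~\cite{Sp} and Everest~\cite{Ev}. The closest
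result is due to Skriganov~\cite{Sk}. He obtains the
error~$\bigo(t^{(K-1)\kappa/(1+\kappa)+\epsilon})$ in the lattice point problem
under the hypothesis that
\begin{equation}\label{eq:hyp}
q^{1+\kappa}\prod_{p\in P\setminus\{p_0\}}
\Bigl\|q\frac{\log p}{\log p_0}\Bigr\|\gg1\qquad(q\in\mathbb N,\ p_0\in P),
\end{equation}
where~$\|\cdot\|$ is the distance to the nearest integer.

What is known about~\eqref{eq:hyp} has changed recently. The proof by
OpenAI~\cite{OAI} that~$\pi$ has irrationality exponent~$2$ was extended to
logarithms of rationals by Liu, Jiang and Zhang~\cite{LJZ}.
Chudnovsky~\cite{Ch1,Ch2} then showed that an irrational ratio of two such
logarithms has exponent at most~$3$, and found the optimal linear independence
measure for~$1$ and several logarithms. Applied to each subset of~$P$, with
Khintchine's transference principle, his measure gives~\eqref{eq:hyp}
whenever~$1+\kappa>2h$, where~$h=1+\frac12+\dots+\frac1{K-1}$. Skriganov's
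exponent then becomes~$(K-1)(1-\frac1{2h})$. This equals the exponent
in~\eqref{eq:intro} for~$K=2$, is larger for every~$K\ge3$, and is asymptotic
to~$K$.

We avoid~\eqref{eq:hyp} and use instead a product inequality for the logarithms
themselves. It is proved in full in Section~\ref{sec:main}, by a variant of the
method of~\cite{OAI}. No result of the preprints just cited is needed for our
theorems.

We expect that~$(K-1)/2$ can be replaced by~$0$ in~\eqref{eq:intro}, but we do
not prove this. By Remark~\ref{rem:conj} it is equivalent to~\eqref{eq:hyp} for
all~$\kappa>0$, which is open even for~$P=\{3,5\}$.

Throughout, $\epsilon>0$ is arbitrary, $\mathbb N_0=\mathbb N\cup\{0\}$, and
implied constants may depend on the system and on~$\epsilon$.

\section{Finite combinatorial rank}\label{sec:rank}

We need only the following description of the periodic points of a system of
finite combinatorial rank; see~\cite[Lem.~2.1, Th.~2.5 and~\S5]{EMSW}, which
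rest on work of Miles~\cite{Mi}. There are a finite
family~$(\mathbb K_v)_{v\in T}$ of non-archimedean local fields and
units~$\xi_v\in\mathbb K_v$, none a root of unity, such that
\[
\fix_\alpha(n)=\prod_{v\in T}|\xi_v^n-1|_v^{-1},
\]
the absolute values being normalized. We exclude the trivial
case~$T=\varnothing$. Say that the system has \emph{characteristic zero} if
every~$\mathbb K_v$ does. Connected systems have characteristic zero.

Let~$p$ be the residue characteristic of~$\mathbb K_v$ (we write~$v\mid p$), and
let~$\ell_v$ be the order of~$\xi_v$ in the residue field. The
factor~$|\xi_v^n-1|_v^{-1}$ is~$1$ unless~$\ell_v\mid n$, and then it depends
only on~$e=\ord_p n$. In characteristic~$p$ it
equals~$|\xi_v^{\ell_v}-1|_v^{-p^e}$. In characteristic zero we
have~$|x^p-1|_v=|p|_v|x-1|_v$ for~$x$ near~$1$. Hence there is an~$e_v\ge1$ such
that, for~$e\ge e_v$, increasing~$e$ by one multiplies the factor
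by~$p^{[\mathbb K_v:\mathbb Q_p]}$. (At a ramified place the local degree is
needed here, rather than the residue degree used in~\cite[Lem.~2.6]{EMSW}.)

For a system of characteristic zero, let~$M$ be a common multiple of all
the~$\ell_v$ and~$p^{e_v}$. For~$g\mid M$ put
\[
r_p(g)=\sum_{v\mid p,\ \ell_v\mid g}[\mathbb K_v:\mathbb Q_p],
\]
and define
\[
\sigma=\max_p r_p(M)-1,\qquad P=\{p: r_p(M)=\sigma+1\},\qquad K=|P|.
\]
The next lemma is an explicit form of~\cite[Th.~3.4]{EMSW}. It shows
that~$\sigma$ and~$K$ have the meaning given to them in the introduction.

\begin{lemma}\label{lem:series}
For a system of characteristic zero,
\[
\dirichlet_\alpha(z)=A(z)\prod_{p\in P}(1-p^{\sigma-z})^{-1},
\]
where~$A(z)=\sum_{b\ge1}a_bb^{-z}$ converges absolutely for~$\Re z>\sigma-1$
and~$A(\sigma)>0$.
\end{lemma}

\begin{proof}
Each~$n$ is uniquely~$gk$ with~$g\mid M$ and~$\gcd(k,M/g)=1$, and
then~$\fix_\alpha(n)=\fix_\alpha(g)\prod_pp^{r_p(g)\ord_pk}$. Substitute this
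into~$\zeta(z+1)\dirichlet_\alpha(z)=\sum_n\fix_\alpha(n)n^{-1-z}$. The sum
over~$k$ is an Euler product, and we obtain
\[
\dirichlet_\alpha(z)=\prod_{p\mid M}(1-p^{-1-z})
\sum_{g\mid M}\frac{\fix_\alpha(g)}{g^{1+z}}
\prod_{p\mid M,\ p\nmid M/g}\bigl(1-p^{r_p(g)-1-z}\bigr)^{-1}.
\]
Multiplication by~$\prod_{p\in P}(1-p^{\sigma-z})$ cancels every factor
with~$r_p(g)=\sigma+1$. The remaining geometric series converge absolutely
for~$\Re z>\sigma-1$. At~$z=\sigma$ every term is then non-negative, and the
term~$g=M$ is positive.
\end{proof}

\section{Orbit-growth asymptotics}

For a system of characteristic zero put
\[
G(s)=\frac{\dirichlet_\alpha(\sigma+s)}{\sigma+s},\qquad
B_\alpha(t)=\Res_{s=0}G(s)e^{ts},
\]
and define the error term by
\[
E_\alpha(t)=e^{-\sigma t}\pi_\alpha(e^t)-B_\alpha(t).
\]
By Lemma~\ref{lem:series}, $B_\alpha$ is a polynomial whose leading term
is~$A(\sigma)/\prod_{p\in P}\log p$ times~$t^K/K!$ if~$\sigma=0$, and
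times~$t^{K-1}/(\sigma(K-1)!)$ if~$\sigma>0$.

For~$t\ge2$, $q\in\mathbb N$ and~$p_0\in P$ let
\[
\rho_{p_0}(q,t)=\frac1q\prod_{p\in P\setminus\{p_0\}}
\Bigl(\Bigl\|q\frac{\log p}{\log p_0}\Bigr\|+\frac1t\Bigr)^{-1},
\qquad \cR_P(t)=\max_{p_0,\,q}\rho_{p_0}(q,t).
\]
Since~$1/q\le\rho_{p_0}(q,t)\le t^{K-1}/q$, we have~$1\le\cR_P(t)\le t^{K-1}$.
This quantity controls the error in both directions.

\begin{theorem}\label{thm:order}
For a system of finite combinatorial rank and characteristic zero, and all
large~$t$,
\begin{gather}
E_\alpha(t)\ll\cR_P(t)(\log t)^{K+1},\label{eq:upper}\\
\frac1t\int_0^\infty E_\alpha(u)^2e^{-2u/t}\,du\gg\cR_P(t)^2+(\log t)^{K-1}.
\label{eq:lower}
\end{gather}
Consequently~$E_\alpha(t)$ is not~$\mathrm o((\log t)^{(K-1)/2})$, and
\begin{equation}\label{eq:exponent}
\inf\{\lambda\ge0:E_\alpha(t)=\bigo(t^\lambda)\}
=\limsup_{t\to\infty}\frac{\log\cR_P(t)}{\log t}.
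\end{equation}
\end{theorem}

The best exponent therefore depends only on~$P$. The main theorem bounds it.

\begin{theorem}\label{thm:main}
For every set~$P$ of~$K$ primes, $\cR_P(t)\ll t^{(K-1)/2+\epsilon}$. Hence for
every system of finite combinatorial rank and characteristic zero, and in
particular for every connected one,
\[
\pi_\alpha(N)=N^\sigma B_\alpha(\log N)
+\bigo\bigl(N^\sigma(\log N)^{(K-1)/2+\epsilon}\bigr).
\]
\end{theorem}

The implied constants here are not effective. The formula is an asymptotic one
unless~$\sigma>0$ and~$K=1$. The next theorem treats that case and the systems
not of characteristic zero, so that every system of finite combinatorial rank is
covered. Write~$\{\cdot\}$ for the fractional part.

\begin{theorem}\label{thm:rest}
Let~$(X,\alpha)$ have finite combinatorial rank.
\begin{enumerate}
\item If it has characteristic zero, $\sigma>0$ and~$P=\{p\}$, then
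\[
\pi_\alpha(N)=N^\sigma\Psi(\log_pN)+\bigo(N^{\sigma-1+\epsilon}),
\]
where
\[
\Psi(u)=\frac1{1-p^{-\sigma}}\sum_{b\ge1}\frac{a_b}{b^\sigma}\,
p^{-\sigma\{u-\log_pb\}}
\]
has period~$1$ and is not constant.
\item If it does not have characteristic zero, then there are finitely many
primes~$p_j$, not necessarily distinct, and constants~$b_j\in\mathbb N$,
$c_j>0$, $\lambda_j\in\mathbb Z$, $\Lambda_j>1$ such that
\[
\pi_\alpha(N)\sim\sum_jc_jx_j^{\lambda_j}\Lambda_j^{x_j},\qquad
x_j=p_j^{\lfloor\log_{p_j}(N/b_j)\rfloor}.
\]
\end{enumerate}
\end{theorem}

Part~(1) extends~\cite[Th.~3.5]{EMSW} beyond combinatorial rank one.

\begin{remark}\label{rem:conj}
(1) The bound~$E_\alpha(t)\ll t^\epsilon$ holds for all~$\epsilon>0$ if and only
if~\eqref{eq:hyp} holds for all~$\kappa>0$. By~\eqref{eq:exponent} we may
replace~$E_\alpha$ by~$\cR_P$ in this statement. Only~$q\le t^{K-1}$ matter
in~$\cR_P(t)$, so~\eqref{eq:hyp} gives~$\cR_P(t)\ll t^{(K-1)\kappa}$.
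Conversely, given~$q$ and~$p_0$, take~$t=\max_{p\ne p_0}\|q\log p/\log p_0\|^{-1}$.
Then~$t\ll q^3$ by Theorem~\ref{thm:main} for two primes, and the product
in~\eqref{eq:hyp} is~$\gg1/(q\cR_P(t))$.

\noindent(2) If~$P=\{p,p'\}$ and~$\log p/\log p'$ has irrationality
exponent~$\mu$, then~\eqref{eq:exponent} equals~$(\mu-2)/(\mu-1)$. So lowering
the exponent~$\frac12$ for even one system with~$K=2$ would improve the
bound~$\mu\le3$ of~\cite{Ch1} for the corresponding ratio.
\end{remark}

\section{Examples}

\begin{example}
Let~$\alpha$ be dual to~$x\mapsto2x$ on~$\mathbb Z_{(3)}\cap\mathbb Z_{(5)}$, as
in~\cite[Ex.~4.2]{EMSW}. Then
\[
\dirichlet_\alpha(z)=1+\frac{2^{-z}}{1-3^{-z}}+\frac{4^{-z}}{1-5^{-z}}
+\frac{2\cdot4^{-z}}{(1-3^{-z})(1-5^{-z})},
\]
so~$\sigma=0$ and~$P=\{3,5\}$. Computing the residue gives
\[
\pi_\alpha(N)=\frac{(\log(15N/4))^2}{\log3\log5}
+\bigo\bigl((\log N)^{1/2+\epsilon}\bigr).
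\]
The error is not~$\mathrm o(\sqrt{\log\log N})$.
\end{example}

\begin{example}
Let~$P$ be any set of~$K$ odd primes, and let~$\alpha$ be dual to multiplication
by~$1+\prod_{p\in P}p$ on~$\bigcap_{p\in P}\mathbb Z_{(p)}$.
Then~$\fix_\alpha(n)=\prod_{p\in P}p^{1+\ord_pn}$
and~$\dirichlet_\alpha(z)=\prod_{p\in P}(p-p^{-z})/(1-p^{-z})$, so
\[
B_\alpha(t)=\prod_{p\in P}\frac{p-1}{\log p}\,
\Biggl(\frac{t^K}{K!}+\frac{t^{K-1}}{2(K-1)!}
\sum_{p\in P}\frac{p+1}{p-1}\log p+\cdots\Biggr).
\]
By Theorem~\ref{thm:main} the first~$\lfloor K/2\rfloor+1$ terms of~$B_\alpha$
form an asymptotic expansion of~$\pi_\alpha(e^t)$. The product of~$r$ copies of
this system has the same set~$P$ and~$\sigma=r-1$.
\end{example}

\section{Proof of Theorem~\ref{thm:order}}

If~$s=1/t+2\pi\ii\tau$ with~$t\ge2$ and~$\tau$ real, then
\begin{equation}\label{eq:size}
|1-p^{-s}|\asymp\|\tau\log p\|+1/t\qquad(p\in P).
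\end{equation}
When~$p_0$ is understood we write~$\vartheta_p=\log p/\log p_0$.

\subsection{The upper bound}

For real~$h\ne0$ let~$W_h(s)=(e^{h(\sigma+s)}-1)/(h(\sigma+s))$. The integrated
form of Perron's formula gives
\[
\frac{e^{-\sigma t}}h\int_t^{t+h}\pi_\alpha(e^u)\,du
=\frac1{2\pi\ii}\int_{\Re s=1/t}G(s)W_h(s)e^{ts}\,ds.
\]
Since~$\pi_\alpha$ is non-decreasing, $e^{-\sigma t}\pi_\alpha(e^t)$ lies between
the values of this expression at~$h=\pm t^{-K}$. Take either sign.

Fix~$c\in(0,\frac12)$ with~$c<2\pi/\log p$ for all~$p\in P$. The only pole of~$G$
in the rectangle with vertices~$1/t\pm\ii c$ and~$-c\pm\ii c$ is at~$0$. The
integrand is bounded on the top, bottom and left sides, and~$W_h=1+\bigo(|h|)$
on the unit disc. So the segment~$|\Im s|\le c$ contributes~$B_\alpha(t)+\bigo(1)$.
By Lemma~\ref{lem:series} and~\eqref{eq:size}, the rest of the line contributes
\[
\ll\int_{c/2\pi}^\infty\min\Bigl(\frac1\tau,\frac{t^K}{\tau^2}\Bigr)
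\prod_{p\in P}\Bigl(\|\tau\log p\|+\frac1t\Bigr)^{-1}d\tau .
\]
On summing over dyadic intervals, we see that~\eqref{eq:upper} follows from
\begin{equation}\label{eq:mean}
\int_U^{2U}\prod_{p\in P}\Bigl(\|\tau\log p\|+\frac1t\Bigr)^{-1}d\tau
\ll U\cR_P(t)(\log t)^K\qquad(U\ge c/2\pi).
\end{equation}

We prove this by a spacing argument of the kind used in~\cite{Sk}.
Divide~$[U,2U]$ into~$\bigo((\log t)^K)$ sets according to the powers of
two~$\delta_p\in[1/t,1]$ for
which~$\delta_p/2<\|\tau\log p\|+1/t\le\delta_p$. It is enough to show that each
set has measure~$\ll U\cR_P(t)\prod_p\delta_p$. Choose~$p_0$ with~$\delta_{p_0}$
least, and for~$\tau$ in the set let~$q$ be an integer nearest to~$\tau\log p_0$.

If~$q=0$ occurs, then every~$\delta_p\gg1$ and the bound is trivial.
Otherwise~$1\le q\ll U$ and~$\|q\vartheta_p\|\ll\delta_p$ for all~$p$. The
difference of two such~$q$ also has the last property. By the definition
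of~$\cR_P$, a positive integer with this property
is~$\gg(\cR_P(t)\prod_{p\ne p_0}\delta_p)^{-1}$. Hence there
are~$\ll U\cR_P(t)\prod_{p\ne p_0}\delta_p$ values of~$q$. Each accounts for a
set of~$\tau$ of measure~$\ll\delta_{p_0}$, and~\eqref{eq:mean} follows.

\subsection{The lower bound}

Fix~$p_0\in P$, and write~$\rho_q=\rho_{p_0}(q,t)$ and~$y_q=2\pi q/\log p_0$.
Call~$q$ \emph{regular} if~$|A(\sigma+\ii y_q)|\ge A(\sigma)/2$. Apply
Dirichlet's approximation theorem to the phases in a long partial sum of the
absolutely convergent series for~$A$. This gives a constant~$k_0$ such that
every~$q$ has a regular multiple~$kq$ with~$k\le k_0$.
As~$\rho_{kq}\ge k_0^{-K}\rho_q$, the regular~$q$ carry a positive proportion
of~$\sum_q\rho_q^2$.

For~$\Re s>0$, the Laplace transform
$\widehat E(s)=\int_0^\infty E_\alpha(u)e^{-su}du$ is~$G(s)$ minus its principal
part at~$0$. Let~$q$ be regular, $t$ large and~$s=1/t+\ii y$
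with~$|y-y_q|\le1/t$. Since~$A'$ is bounded on~$\Re z\ge\sigma$, we
have~$|A(\sigma+s)|\gg1$, so~$|G(s)|\gg t\rho_q\ge t/q$ by~\eqref{eq:size}. The
principal part is~$\bigo(1/q)$, so~$|\widehat E(s)|\gg t\rho_q$. These intervals
of~$y$ are disjoint, and Plancherel's theorem gives
\[
\frac1t\int_0^\infty E_\alpha(u)^2e^{-2u/t}\,du\gg\sum_{q\ge1}\rho_q^2 .
\]
For a suitable~$p_0$ the right side is at least~$\cR_P(t)^2$.

There are~$\gg(\log t)^{K-1}$ vectors~$(\delta_p)_{p\ne p_0}$ of powers of two
in~$[1/t,1/2]$. For each of them Minkowski's theorem gives
a~$q$ with~$1\le q\le\prod\delta_p^{-1}$ and~$\|q\vartheta_p\|\le\delta_p$. The
numbers~$2\delta_p/(\|q\vartheta_p\|+1/t)$ are then at least~$1$, and their
product is at most~$2^{K-1}\rho_q$. So a given~$q$ arises only
if~$\rho_q\ge2^{1-K}$, and then from at most~$(K+\log_2\rho_q)^{K-1}\ll\rho_q^2$
vectors. Thus~$\sum_q\rho_q^2\gg(\log t)^{K-1}$, which proves~\eqref{eq:lower}.

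The last two assertions of the theorem follow from~\eqref{eq:upper}, and from
substituting an assumed bound for~$E_\alpha$ into~\eqref{eq:lower}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The arithmetic input is the following.

\begin{proposition}\label{prop:product}
If~$p_1,\dots,p_n$ are distinct primes and~$\epsilon>0$, then
\[
q^{1+\epsilon}\|q\log p_1\|\cdots\|q\log p_n\|\gg1\qquad(q\in\mathbb N).
\]
\end{proposition}

Assume this for now, and let~$t$ be large. To bound~$\rho_{p_0}(q,t)$ we may
suppose that~$q\le t^{K-1}$. By Dirichlet's theorem there are
integers~$1\le k\le\sqrt t$ and~$q'$ with~$|kq/\log p_0-q'|\le t^{-1/2}$.
Then~$1\le q'\ll q\sqrt t$, and
\[
\|q'\log p_0\|\ll t^{-1/2},\qquad
\|q'\log p\|\ll\sqrt t\,\Bigl(\|q\vartheta_p\|+\frac1t\Bigr)\quad(p\ne p_0).
\]
Therefore
\[
t^{-K\epsilon}\ll q'\prod_{p\in P}\|q'\log p\|
\ll\frac{t^{(K-1)/2}}{\rho_{p_0}(q,t)} .
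\]
This is the required bound for~$\cR_P$, and Theorem~\ref{thm:main} follows
from~\eqref{eq:upper}.

It remains to prove the proposition. With every factor~$\|q\log p_k\|$ replaced
by the largest of them, it is equivalent by transference to the theorem
of~\cite{Ch2} for these primes. The framework of our proof comes
from~\cite{OAI}, as adapted to logarithms in~\cite{LJZ,Ch1}: many approximations
of widely separated sizes, weighted simplices of monomials, and truncated
logarithms. We replace the interpolation determinant of those papers by an
auxiliary polynomial. It is made small on an increasing chain of sets of curves,
and this lets each logarithm contribute its own exponent.

\subsection{A zero estimate}

Fix positive integers~$m,v,w_0,\dots,w_m,H$, and write~$\bw=(w_1,\dots,w_m)$.
Say that~$\Phi\in\mathbb C[Y,X_1,\dots,X_m]$ has \emph{size at most~$H$} if each
of its monomials~$Y^hX^{\ba}$ has~$vh\le H$ and~$\bw\cdot\ba\le H$. At a
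point~$(y,\bx)\in\mathbb C^\times\times\mathbb C^m$ use the local coordinates
\[
u_0=\log(Y/y),\qquad u_i=X_i-x_i-u_0\quad(1\le i\le m).
\]
Give~$u_j$ the weight~$w_j$. The \emph{order} of~$\Phi$ at the point is the least
weight of a monomial in its Taylor series.

The next lemma is a form of the interpolation theorems of~\cite{OAI,LJZ,Ch1}. Its
proof uses their ideas, together with Philippon's multiplicity
estimate~\cite{Ph}; compare also Nakamaye's proof of Dyson's lemma~\cite{Na}.

\begin{lemma}\label{lem:zero}
Let~$0<\theta'<\theta\le1$ and~$\eta=(\theta-\theta')/m$. Suppose that
\begin{equation}\label{eq:separated}
w_j>m!^2\eta^{-m}w_{j-1}\qquad(1\le j\le m),
\end{equation}
and that~$H$ and~$\theta'H$ are multiples of~$v,w_0,\dots,w_m$. If some~$\Phi\ne0$
of size at most~$H$ has order at least~$\theta H$ at~$J$ points with distinct
non-zero $Y$-coordinates, then
\[
J\theta'^{\,m+1}\le(m+1)w_0/v.
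\]
\end{lemma}

\begin{proof}
The commuting derivations~$D_0=Y\partial_Y+\sum_i\partial_{X_i}$
and~$D_i=\partial_{X_i}$ do not increase size, and~$D_j=\partial/\partial u_j$
at every point. Give~$D_j$ the weight~$w_j$. For~$0\le r\le m$ let~$I_r$ be the
ideal of~$\mathbb C[Y^{\pm1},X_1,\dots,X_m]$ generated by the
derivatives~$D^{\bc}\Phi$ with~$D^{\bc}$ of weight at most~$r\eta H$.

\emph{Step 1: the zero set~$V(I_m)$ contains no irreducible curve on which~$Y$ is
non-constant.} Suppose that~$\Gamma$ is such a curve. Choose irreducible
components~$Z_r$ of~$V(I_r)$ with~$Z_0\supseteq\dots\supseteq Z_m\supseteq\Gamma$.
Their dimensions lie between~$1$ and~$m$, so~$Z_r=Z_{r+1}=Z$ for some~$r$.
Let~$k\ge1$ be the codimension of~$Z$, let~$(\mathcal O,\mathfrak p)$ be the
local ring at its generic point, and let~$L$ be the length
of~$\mathcal O/I_r\mathcal O$. We bound~$L$ in two ways.

Put~$X_0=Y$. Let~$S$ be the set of~$j$ such that, on~$Z$, the function~$X_j$ is
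algebraic over~$\mathbb C(X_0,\dots,X_{j-1})$. Then~$|S|=k$, $0\notin S$, and
the~$X_j$ with~$j\notin S$ form a transcendence basis of~$\mathbb C(Z)$. Over the
field they generate, $Z$ is an isolated zero of the generators of~$I_r$, which
have degree at most~$H/w_j$ in~$X_j$ for~$j\in S$. It is still an isolated zero
of~$k$ general linear combinations of the generators. B\'ezout's inequality
on~$(\mathbb P^1)^k$ (see~\cite[\S12.2]{Fu}) gives
\begin{equation}\label{eq:bezout}
L\le k!\prod_{j\in S}H/w_j .
\end{equation}

The forms~$\varpi_0=dY/Y$ and~$\varpi_j=dX_j-dY/Y$ are dual to the~$D_j$, and
those with~$j\notin S$ form a basis of the differentials of~$\mathbb C(Z)$.
Let~$i=\min S$. On~$Z$ the form~$\varpi_i$ is a combination
of~$\varpi_0,\dots,\varpi_{i-1}$. It is not zero, because~$dY/Y$ has non-zero
residues and so is not exact. We may therefore exchange it for some~$\varpi_h$
with~$h<i$ in the basis. Put~$S'=(S\setminus\{i\})\cup\{h\}$. The~$D_j$
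with~$j\in S'$ then span a complement to the tangent space of~$Z$ at a general
point. So there are~$g_j\in\mathfrak p$
with~$D_{j'}g_j\equiv\delta_{jj'}\pmod{\mathfrak p}$ for~$j,j'\in S'$.

List the~$\bc\in\mathbb N_0^{S'}$ of weight at most~$\eta H$
as~$\bc_1,\bc_2,\dots$, in order of non-decreasing total degree. By Leibniz's
rule,
\[
\mathfrak q_l=\{g\in\mathcal O: D^{\bc_1}g,\dots,D^{\bc_l}g\in\mathfrak p\}
\]
is an ideal. It contains~$I_r$, since~$I_{r+1}\subset\mathfrak p$. The monomial
in the~$g_j$ with exponent~$\bc_l$ lies in~$\mathfrak q_{l-1}$ but not
in~$\mathfrak q_l$. Hence~$L$ is at least the number of the~$\bc_l$, so
\[
L\ge\frac1{k!}\prod_{j\in S'}\eta H/w_j .
\]
With~\eqref{eq:bezout} this gives~$w_i/w_h\le k!^2\eta^{-k}$,
contradicting~\eqref{eq:separated}.

\emph{Step 2: an intersection number.} Regard~$\mathbb C^\times\times\mathbb C^m$
as an open subset of~$V=\mathbb P^1\times\mathbb P(1,w_1,\dots,w_m)$. The
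polynomials of size at most~$H$ are the sections of the ample line
bundle~$\mathcal L$ of bidegree~$(H/v,H)$, and
\[
\mathcal L^{m+1}=(m+1)H^{m+1}/(vw_1\cdots w_m).
\]
Let~$\mathfrak a$ be the ideal sheaf that is trivial away from the~$J$ points,
and whose completion at each of them is generated by
the~$u_j^{\theta'H/w_j}$, $0\le j\le m$. Its Samuel multiplicity at each point
is~$(\theta'H)^{m+1}/(w_0\cdots w_m)$. A function of order at least~$\theta'H$
at one of the points vanishes, along any branch of a curve through that point, to
at least the order of~$\mathfrak a$.

Blow up~$\mathfrak a$, with exceptional divisor~$\mathcal E$. We claim
that~$\mathcal L-\mathcal E$ is nef. Its degree is positive on contracted curves,
since~$-\mathcal E$ is relatively ample, and on curves that miss~$\mathcal E$.
Any other irreducible curve is the strict transform of a curve~$\Gamma$ through
some of the~$J$ points. It suffices to find a section of~$\mathcal L$, not
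identically zero on~$\Gamma$, with order at least~$\theta'H$ along~$\Gamma$ at
each of those points. If~$Y$ is non-constant on~$\Gamma$, then by Step~1 one of
the generators of~$I_m$ will do. If~$Y$ is constant, then~$\Gamma$ contains just
one of the points, say~$(y,\bx)$, and~$u_i=X_i-x_i$ on~$\Gamma$. In that
case~$(X_i-x_i)^{H/w_i}$ will do for some~$i$.

By Kleiman's theorem a nef divisor has non-negative top
self-intersection~\cite[Th.~1.4.9]{La}. Also~$-(-\mathcal E)^{m+1}$ is the sum of
the Samuel multiplicities~\cite[\S4.3]{Fu}. Thus
\[
0\le(\mathcal L-\mathcal E)^{m+1}
=\frac{H^{m+1}}{w_1\cdots w_m}
\Bigl(\frac{m+1}v-\frac{J\theta'^{\,m+1}}{w_0}\Bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:product}}

Suppose that the proposition is false. By passing to a subsequence and reordering
the primes, we find~$0\le\omega_1\le\dots\le\omega_n$ with~$\sum\omega_k>1$ such
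that
\begin{equation}\label{eq:good}
\|q\log p_k\|\le q^{-\omega_k}\qquad(1\le k\le n)
\end{equation}
for infinitely many~$q$. Put~$\nu_k=1+\omega_k$ and~$\nu_0=0$.

\subsubsection*{Parameters}
Choose a rational~$\gamma\in(0,1)$ with~$\gamma\nu_n\le\sum\omega_k-1$. Then
choose a rational~$\delta\in(0,\frac1{n+1})$ so small that
\[
\theta=1-(n+1-\gamma)\delta\quad\text{and}\quad\theta'=1-(n+1-\gamma/2)\delta
\]
satisfy~$\theta'>e^{-(n+1)\delta}$. Next let~$m$ be large, and put
\[
R=\lfloor e^{\delta m}/m^2\rfloor,\qquad w_0=m,\qquad v=mR.
\]
For large~$m$ we have
\begin{equation}\label{eq:toomany}
R^{n+1}\theta'^{\,m+1}>m+1 .
\end{equation}
Choose solutions~$q_1,\dots,q_m$ of~\eqref{eq:good} such that the
weights~$w_i=\lceil\log q_i\rceil$ satisfy~\eqref{eq:separated} and~$w_1\ge m^2$.
Finally, let~$H$ be large in terms of all these choices, and divisible as in
Lemma~\ref{lem:zero}.

Write~$x\lesssim y$ if~$x\le e^{CH/m}y$, where~$C$ depends only on the~$p_k$
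and~$\omega_k$, and in particular not on~$m$. If~$\bw\cdot\ba\le H$
then~$|\ba|\le H/m^2$, so any quantity of the form~$\bigo(R)^{|\ba|}$
is~$\lesssim1$. The number~$\mathcal U$ of monomials of size at most~$H$ grows
polynomially in~$H$, so~$\mathcal U\lesssim1$ as well. Put
\[
Q_i=q_i\lcm(1,2,\dots,\lfloor w_i/m\rfloor).
\]
Chebyshev's estimate gives
\begin{equation}\label{eq:Q}
e^{\bw\cdot\ba}\lesssim Q^{\ba}\lesssim e^{\bw\cdot\ba}\qquad(\bw\cdot\ba\le H).
\end{equation}

Let~$x_{ik}$ be a point of~$q_i^{-1}\mathbb Z$ nearest to~$\log p_k$, and
put~$\Delta_k=(x_{ik}-\log p_k)_{1\le i\le m}$. The $i$th entry of~$\Delta_k$ has
modulus at most~$q_i^{-\nu_k}\le e^{\nu_n}e^{-\nu_kw_i}$.
For~$\bs\in\{0,\dots,R-1\}^n$ put
\[
y_{\bs}=\prod_kp_k^{s_k},\qquad
\bx_{\bs}=\Bigl(\sum_ks_kx_{ik}\Bigr)_{1\le i\le m}
=(\log y_{\bs})\mathbf1+\sum_ks_k\Delta_k .
\]
The~$R^n$ integers~$y_{\bs}$ are distinct. We shall construct~$\Phi\ne0$ of size
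at most~$H$ with order at least~$\theta H$ at every~$(y_{\bs},\bx_{\bs})$. By
Lemma~\ref{lem:zero} this contradicts~\eqref{eq:toomany}.

\subsubsection*{The auxiliary polynomial}
Take
\[
\Phi=\sum_{vh\le H,\ \bw\cdot\ba\le H}c_{h,\ba}\,Y^h\prod_i(Q_iX_i)^{a_i},
\qquad c_{h,\ba}\in\mathbb Z.
\]
For~$\bb\in\mathbb N_0^m$ with~$\bw\cdot\bb\le H$
write~$\Phi_{\bb}=\partial_X^{\bb}\Phi/\bb!$ and~$\kappa(\bb)=1-\bw\cdot\bb/H$,
and define the entire functions
\[
f_{\bs,\bb}(z)=e^{-H}\Phi_{\bb}\Bigl(e^z,\ z\mathbf1+\sum_ks_k\Delta_k\Bigr).
\]
Let~$\varrho=1+R\sum_k\log p_k$, and let~$|f|_\varrho$ denote the maximum
of~$|f|$ on~$|z|\le\varrho$. Since~$h\le H/(mR)$, the remarks above
and~\eqref{eq:Q} show that
\begin{equation}\label{eq:trivial}
|f_{\bs,\bb}|_{e\varrho}\lesssim\max|c_{h,\ba}| .
\end{equation}

Call~$(\bs,\bb)$ \emph{prescribed} if, for some~$0\le k<n$,
\[
s_{k+1}=\dots=s_n=0\quad\text{and}\quad\kappa(\bb)>(k+1)\delta .
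\]
For each prescribed pair and each~$0\le j\le2H$, the
number~$\varrho^jf_{\bs,\bb}^{(j)}(0)/j!$ is a real linear form in
the~$c_{h,\ba}$. Let~$\mathcal V$ be the number of these forms. Comparing the
volumes of simplices gives
\[
\limsup_{H\to\infty}\frac{\mathcal V}{\mathcal U}
\le2mR\sum_{k=0}^{n-1}R^k\bigl(1-(k+1)\delta\bigr)^m
\le2m\sum_{k=1}^{n}(Re^{-\delta m})^{k}\le\frac{2n}m,
\]
so we may assume that~$\mathcal V\le3n\,\mathcal U/m$.

Let the~$c_{h,\ba}$ range over the integers in~$[0,e^{12nH/m}]$. There are more
than~$e^{4H\mathcal V}$ choices. By~\eqref{eq:trivial}, for large~$m$ each form
takes its values in~$[-e^H,e^H]$, which is covered by at most~$e^{4H}$ intervals
of length~$e^{-2H}$. The box principle therefore gives~$\Phi\ne0$
with~$|c_{h,\ba}|\lesssim1$ for which all the forms have modulus at
most~$e^{-2H}$. The Taylor coefficients with~$j>2H$ are controlled
by~\eqref{eq:trivial} and Cauchy's inequality. Thus
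\begin{equation}\label{eq:small}
\begin{aligned}
|f_{\bs,\bb}|_\varrho&\lesssim1&&\text{for all pairs},\\
|f_{\bs,\bb}|_\varrho&\lesssim e^{-2H}&&\text{for prescribed pairs}.
\end{aligned}
\end{equation}

\subsubsection*{Extrapolation}
We claim that for every~$\bs$, and every~$\bb$ with~$\bw\cdot\bb\le\theta H$,
\begin{equation}\label{eq:extra}
|f_{\bs,\bb}|_\varrho\lesssim e^{-(\kappa(\bb)+\gamma\delta)H}.
\end{equation}
Put~$\bs(k)=(s_1,\dots,s_k,0,\dots,0)$. For any~$\bc$, Taylor's formula gives
\[
f_{\bs(k),\bc}=\sum_{\bc'\ge\bc}\binom{\bc'}{\bc}(s_k\Delta_k)^{\bc'-\bc}
f_{\bs(k-1),\bc'} .
\]
Apply this for~$k=n,\dots,1$, each time selecting the largest term. We obtain
indices~$\bb=\bb_n\le\bb_{n-1}\le\dots\le\bb_0$ such that,
with~$\kappa_k=\kappa(\bb_k)$,
\[
|f_{\bs(k),\bb_k}|_\varrho\lesssim
e^{-\nu_k(\kappa_k-\kappa_{k-1})H}\,|f_{\bs(k-1),\bb_{k-1}}|_\varrho .
\]
The exponential factors here are at most~$1$. If~$\kappa_k>(k+1)\delta$ for
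some~$k<n$, then~$(\bs(k),\bb_k)$ is prescribed.
So~$|f_{\bs,\bb}|_\varrho\lesssim e^{-2H}$, which implies~\eqref{eq:extra}.

Otherwise~$\kappa_k\le(k+1)\delta$ for all~$k<n$. Since the~$\nu_k$ are
non-decreasing and~$\kappa_n\ge(n+1-\gamma)\delta$,
\begin{align*}
\sum_{k=1}^n\nu_k(\kappa_k-\kappa_{k-1})
&=\nu_n\kappa_n-\sum_{k=0}^{n-1}(\nu_{k+1}-\nu_k)\kappa_k\\
&\ge\nu_n\bigl(\kappa_n-(n+1)\delta\bigr)+\delta\sum_{k=1}^n\nu_k\\
&=\kappa_n+\omega_n\bigl(\kappa_n-(n+1)\delta\bigr)
+\delta\Bigl(\sum_{k=1}^n\omega_k-1\Bigr)\\
&\ge\kappa_n+\gamma\delta .
\end{align*}
Now~\eqref{eq:extra} follows from the first bound in~\eqref{eq:small}.

\subsubsection*{Vanishing}
Fix~$\bs$, and put~$\zeta=e^{u_0}-1$. Replacing~$u_0$ by~$\zeta$, with the same
weight~$m$, does not change orders. The expansion of~$\Phi$
at~$(y_{\bs},\bx_{\bs})$ is
\[
\Phi\bigl(y_{\bs}(1+\zeta),\ \bx_{\bs}+\log(1+\zeta)\mathbf1+\mathbf u\bigr)
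=\sum_{j,\bb}\phi_{j,\bb}\,\zeta^j\mathbf u^{\bb},
\]
where~$\mathbf u=(u_1,\dots,u_m)$. Let~$\phi_{j,\bb}$ be a non-zero coefficient
of least weight, and suppose that~$mj+\bw\cdot\bb<\theta H$.

In the $i$th coordinate, replace~$\log(1+\zeta)$ by its Taylor
polynomial~$l_i(\zeta)$ of degree~$\lfloor w_i/m\rfloor$. This amounts to adding
to~$u_i$ terms of weight greater than~$w_i$, so it leaves the coefficients of
least weight unchanged. Hence~$\phi_{j,\bb}$ is the coefficient of~$\zeta^j$ in
\[
\Phi_{\bb}\bigl(y_{\bs}(1+\zeta),\ (x_{\bs,i}+l_i(\zeta))_i\bigr).
\]
Now~$\Phi_{\bb}\in Q^{\bb}\,\mathbb Z[Y,Q_1X_1,\dots,Q_mX_m]$
and~$Q_i(x_{\bs,i}+l_i(\zeta))\in\mathbb Z[\zeta]$. So~$\phi_{j,\bb}$ is a
non-zero integer multiple of~$Q^{\bb}$.

On the other hand, $\phi_{j,\bb}$ is the coefficient of~$\zeta^j$
in~$e^Hf_{\bs,\bb}(\log y_{\bs}+\log(1+\zeta))$. Apply Cauchy's inequality
on~$|\zeta|=\frac12$, and use~$j\le H/m$, \eqref{eq:extra} and~\eqref{eq:Q}.
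This gives
\[
|\phi_{j,\bb}|\le2^je^H|f_{\bs,\bb}|_\varrho
\lesssim e^{\bw\cdot\bb-\gamma\delta H}\lesssim Q^{\bb}e^{-\gamma\delta H}.
\]
Thus~$\gamma\delta\le C/m$, which is false for large~$m$. So~$\Phi$ has order at
least~$\theta H$ at all~$R^n$ points, and the proposition is proved.\qed

\section{Proof of Theorem~\ref{thm:rest}}

(1) By Lemma~\ref{lem:series},
\[
\pi_\alpha(N)=\sum_{b\le N}a_b\,
\frac{p^{\sigma(\lfloor\log_p(N/b)\rfloor+1)}-1}{p^\sigma-1}.
\]
Since~$\sigma\ge1$ and~$A$ converges absolutely at~$\sigma-1+\epsilon$, this
differs from~$N^\sigma\Psi(\log_pN)$ by
\[
\ll\sum_{b\le N}|a_b|+N^\sigma\sum_{b>N}|a_b|b^{-\sigma}\ll N^{\sigma-1+\epsilon}.
\]
The mean of~$\Psi$ is~$A(\sigma)/(\sigma\log p)=B_\alpha$. If~$\Psi$ were
constant we would have~$E_\alpha(t)\to0$, contrary to Theorem~\ref{thm:order}.

(2) Let~$p$ run over the positive characteristics of the fields~$\mathbb K_v$.
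By Section~\ref{sec:rank},
\[
\log\fix_\alpha(n)\ll\log n+\max_pp^{\ord_pn}.
\]
For any~$n\le N$ we have~$\pi_\alpha(N)\ge\fix_\alpha(n)/n$.
Taking~$n=\ell_vp^e>N/p$, with~$\mathbb K_v$ of characteristic~$p$, shows
that~$\pi_\alpha(N)\ge e^{cN}$ for some~$c>0$ and all large~$N$. If~$b_0$ is a
large constant, then the lengths that are not of the form~$bp^e$
with~$b\le b_0$ and~$p\nmid b$ contribute only~$\bigo(e^{cN/2})$
to~$\pi_\alpha(N)$. Two different pairs~$(b,p)$ share only finitely many lengths.

Fix such a pair, and let~$x=p^e$ be large. For each~$d\mid b$,
Section~\ref{sec:rank} shows that~$\fix_\alpha(dx)$ and~$\fix_\alpha(dx/p)$ are
constant multiples of functions~$x^\lambda\Lambda^x$, with~$\lambda\in\mathbb Z$
and~$\Lambda\ge1$. By M\"obius inversion,
\[
\orbit_\alpha(bx)=\frac1{bx}\sum_{d\mid b}\mu(b/d)
\bigl(\fix_\alpha(dx)-\fix_\alpha(dx/p)\bigr)
\]
is a linear combination of such functions. It is non-negative, so it either
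vanishes for all large~$x$ or is asymptotic to a positive multiple of a
single~$x^\lambda\Lambda^x$. If it vanishes or~$\Lambda=1$, the pair contributes
at most a power of~$N$. If~$\Lambda>1$, the sum of~$\orbit_\alpha(bx)$
over~$x\le N/b$ is asymptotic to its last term. Adding over the finitely many
pairs gives the result.\qed

\end{document}
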